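\documentclass[12pt,a4paper]{scrartcl}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\waist}{waist}

\title{Waist inequalities in all codimensions on complex-like manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  For every $n\ge2$ we construct a closed $n$-manifold with a sequence
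  of finite covers, of unbounded degree, on which every continuous map
  to $\R^k$, $1\le k\le n-1$, has a fibre of measure at least a fixed
  multiple of the total volume. This settles the Riemannian form of
  Gromov's question on topological expanders for all $n$ and all
  $k<n$. As an application, every closed manifold of dimension at least
  $3$ carries metrics of volume one whose waists are arbitrarily large
  in all these codimensions at once.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $M$ be a closed Riemannian $n$-manifold and let $1\le k\le n-1$.
The \emph{waist of $M$ in codimension $k$} is
\begin{equation*}
  \waist_k(M):=\inf_f\,\sup_{y\in\R^k}\Hm^{n-k}\bigl(f^{-1}(y)\bigr),
\end{equation*}
where $f$ runs through all continuous maps $M\to\R^k$ and $\Hm^{j}$ is
the $j$-dimensional Hausdorff measure. A sequence of closed connected
$n$-manifolds $M_i$ of uniformly bounded geometry with
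$\vol M_i\to\infty$ is a \emph{$k$-expander family} if
$\waist_k(M_i)\ge c\vol M_i$ for some $c>0$.

For $k=1$ such families are obtained from graph-like manifolds. One
replaces the vertices and edges of an expander graph by copies of
finitely many building blocks, and the manifold inherits the expansion
of the graph. Egidi and Post~\cite{EP} use this principle, with
Ramanujan graphs, to produce large spectral gaps. They also rescale
graph-like manifolds and implant them in a given manifold in order to
obtain large eigenvalues at volume one.

Two questions arise for $k\ge2$.
\begin{itemize}
\item \emph{For which $n$ and $k$ do $k$-expander families exist?}
  This is the Riemannian form of Gromov's question on topological
  expanders~\cite{Gr}; see \cite{BS,FL}.
\item \emph{On a fixed manifold, is $\waist_k$ bounded by a constant
    times $\vol^{(n-k)/n}$?} This fails for $k=1$ and $n\ge3$.
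  Guth~\cite{Gu10} raised the question for one-dimensional fibres, in
  the case of maps from the $3$-torus to the plane. See~\cite{NRS} for
  a discussion in all dimensions.
\end{itemize}

\subsection{Aim of this article and main results}

We answer both questions by carrying the graph-like construction over
from graphs to simplicial complexes. A graph-like surface has just one
dimension more than its graph. We show that one additional dimension
suffices for a complex of any dimension.

\begin{thm}
  \label{thm:main}
  For every $n\ge2$ there are a closed, connected and oriented
  Riemannian $n$-manifold $M$, connected finite Riemannian covers
  $M_i\to M$ with $\vol M_i\to\infty$, and a constant $c>0$ such that
  \begin{equation}
    \label{eq:main}
    \waist_k(M_i)\ge c\vol M_i
    \qquad\text{for all $i$ and all $1\le k\le n-1$.}
  \end{equation}
\end{thm}

The order of growth in~\eqref{eq:main} is optimal, see
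Section~\ref{sec:scaling}. The base manifold can be chosen to be
negatively curved.

\begin{cor}
  \label{cor:hyp}
  Connected finite covers of unbounded degree
  satisfying~\eqref{eq:main} exist for
  \begin{enumerate}
  \item every closed hyperbolic $3$-manifold;
  \item some closed hyperbolic $4$-manifold;
  \item some closed $n$-manifold with sectional curvature in
    $[-1-\eps,-1]$, for any given $n\ge2$ and $\eps>0$.
  \end{enumerate}
\end{cor}

If we drop the bounds on the geometry, we can prescribe the topology.
The second question then has a negative answer in every case with
$n\ge3$.

\begin{thm}
  \label{thm:any}
  Let $Q$ be a closed connected smooth manifold of dimension $n\ge3$
  and let $\Lambda>0$. There is a smooth metric $g$ on $Q$ with
  \begin{equation*}
    \vol(Q,g)=1
    \qquad\text{and}\qquad
    \waist_k(Q,g)\ge\Lambda\quad\text{for all $1\le k\le n-1$.}
  \end{equation*}
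\end{thm}

The obvious way to turn a $d$-dimensional complex $X$ into a manifold
is to take the boundary of a regular neighbourhood in $\R^{2d+1}$. This
gives dimension $n=2d$, so the expansion of $X$ only controls
codimensions $k\le n/2$. We do not embed $X$ at all. We only keep the
algebraic trace of an embedding, namely a chain map that behaves like
intersection with a non-zero multiple of $X$. We prove that such a map
exists as soon as $n>d$ (Theorem~\ref{thm:exist}). The multiple does no
harm if we compute modulo a large prime.

\subsection{Related works}

\paragraph{Expander families of manifolds:}
Bader and Sauer~\cite{BS} proved a uniform waist inequality in
codimension $2$ for the finite covers of a manifold whose fundamental
group has property~(T). This yields examples for $n\ge4$. Fr\k{a}czyk
and Lowe~\cite{FL} showed that compact octonionic hyperbolic manifolds
form a $2$-expander family. They also obtain $k$-expander families from
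compact quotients of the symmetric space of $\mathrm{SL}(r,\R)$ with
$r$ large. In these examples the dimension is large compared with $k$.
Zung~\cite{Zu} constructed $3$-manifolds which are rational expanders
in all degrees, and $3$-manifolds of large width over $\R^2$. To our
knowledge, no $(n-1)$-expander family was known in any dimension
$n\ge4$. In contrast to \cite{BS,FL}, our results concern suitably
chosen covers, not all covers.

\paragraph{Waist and volume:}
Upper bounds in terms of the volume hold for Euclidean
domains~\cite{Gu07} and for surfaces of given genus~\cite{BaS}.
Counterexamples in codimension one on spheres, built from expander
graphs, are given in~\cite{PS}. Nabutovsky, Rotman and
Sabourau~\cite{NRS} sweep out any closed manifold by $1$-cycles whose
\emph{individual closed curves} have length bounded in terms of the
volume. Theorem~\ref{thm:any} shows that the total length of the fibres
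of a map to $\R^{n-1}$ admits no such bound. In view of~\cite{Zu}, we
claim no priority for the case $n=3$ of Theorem~\ref{thm:any}.

\paragraph{Other related works:}
Topological expanders of bounded degree were constructed in
\cite{KKL,EK}. We use the version for arbitrary coefficients
from~\cite{KM}. Lemma~\ref{lem:fill} is Gromov's filling
argument~\cite{Gr}, see also~\cite{DKW}.
Proposition~\ref{prop:discr} is a parametric variant of the
Federer--Fleming deformation. The use of the doubling map in
Lemma~\ref{lem:lift} is known as Lieberman's trick. Pulling back metrics
from complexes with additional cells of lower dimension, as in
Section~\ref{sec:any}, is a technique from systolic geometry going back
to Babenko~\cite{Ba}. Manifolds of higher dimension modelled on sparse
chain complexes appear in the work of Freedman and Hastings~\cite{FH}.

\subsection{Organisation of the paper}

Section~\ref{sec:complexes} recalls expanding complexes. In
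Section~\ref{sec:waists} we convert a continuous map with small fibres
into a family of small simplicial chains. Complex-like manifolds are
defined and constructed in Section~\ref{sec:c-like}, and
Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.
Section~\ref{sec:examples} contains the proofs of
Corollary~\ref{cor:hyp} and Theorem~\ref{thm:any}.

\section{Simplicial complexes and their expansion}
\label{sec:complexes}

\subsection{Chains, cochains and grids}

We write $C_l$ and $C^l$ for oriented simplicial chains and cochains,
with differentials $\partial$ and $\delta$. Coefficients are integers
unless indicated otherwise. The cochain dual to an oriented simplex
$\tau$ is $\tau^*$, and $\one$ is the $0$-cochain with constant value
$1$. We set $C^{-1}=0$.

For a chain or cochain $a$, we let $|a|$ be the \emph{number of
  simplices in its support}. This quantity is subadditive, and it does
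not increase under multiplication by scalars or reduction modulo a
prime.

Throughout, $n\ge2$ is fixed and $D:=3^n$. A \emph{$k$-grid},
$1\le k\le n-1$, is a triangulation $T$ of a cube in $\R^k$ obtained by
cutting it into congruent small cubes and triangulating these without
new vertices. For a vertex $u$ of $T$, let $N(u)$ consist of $u$ and
its neighbours. Then $N(u)$ has at most $D$ elements, and
$|\delta\tau^*|\le D$ for every simplex $\tau$ of $T$.

\subsection{Cosystolic expanders and Ramanujan complexes}

\begin{defin}
  \label{def:exp}
  A finite connected $d$-dimensional complex $X$ with $\nu$ vertices is
  an \emph{$(L,\theta)$-expander over $\F_p$} if the following holds
  for $0\le l\le d-1$.
  \begin{enumerate}
  \item[(E1)] Every coboundary $b\in C^{l+1}(X;\F_p)$ can be written as
    $b=\delta a$ with $|a|\le L|b|$.
  \item[(E2)] Every cocycle $a\in C^l(X;\F_p)$ with $|a|<\theta\nu$ is
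    a coboundary. For $l=0$ this means $a=0$.
  \end{enumerate}
\end{defin}

This is cosystolic expansion. It is usually formulated with a weighted
and normalised count of simplices. For pure complexes of bounded degree
that count is comparable with $|\cdot|/\nu$, so only the constants are
affected. We use the following known result.

\begin{thm}[\cite{LSV,EK,KM}]
  \label{thm:hdx}
  For every $d\ge1$ there are a finite connected $d$-dimensional
  simplicial complex $X$ and connected finite covers $X_i\to X$, with
  $\nu_i\to\infty$ vertices, having the following property. For every
  prime $p$ there are $L,\theta>0$ such that all $X_i$ are
  $(L,\theta)$-expanders over $\F_p$.
\end{thm}

The complexes are the $d$-skeleta of the Ramanujan complexes
of~\cite{LSV}. Here one fixes a sufficiently thick Bruhat--Tits
building of dimension greater than $d$, and divides it by a descending
chain of sufficiently deep congruence subgroups of a cocompact lattice.
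Cosystolic expansion over $\F_2$ is due to Evra and Kaufman~\cite{EK}.
Kaufman and Mass~\cite{KM} proved that the same complexes expand over
every abelian group; see also~\cite{DD}. It matters for us that $X$ and
$X_i$ do not depend on $p$.

\subsection{An estimate from below for cochain maps}

\begin{lem}
  \label{lem:fill}
  Let $X$ be a $d$-dimensional $(L,\theta)$-expander over $\F_p$ with
  $\nu$ vertices, and let $T$ be a $k$-grid with $k\le d$. If
  $Z\colon C^\bullet(T;\F_p)\to C^\bullet(X;\F_p)$ is a cochain map
  with $Z(\one)\ne0$, then
  \begin{equation*}
    \max_\tau|Z(\tau^*)|\ge\theta\nu\,(1+DL)^{-k}.
  \end{equation*}
\end{lem}

\begin{proof}
  Call the maximum $\beta$ and suppose that
  $(1+DL)^k\beta<\theta\nu$. By descending induction on $l=k,\dots,0$
  we construct linear maps $h\colon C^l(T;\F_p)\to C^{l-1}(X;\F_p)$
  with
  \begin{equation}
    \label{eq:homotopy}
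    \delta h+h\delta=Z
    \qquad\text{and}\qquad
    |h(\tau^*)|\le L(1+DL)^{k-l}\beta
  \end{equation}
  for all $l$-simplices $\tau$. Note that $C^{k+1}(T;\F_p)=0$.

  Put $r:=Z(\tau^*)-h(\delta\tau^*)$. By the induction hypothesis, $r$
  is a cocycle and $|r|\le(1+DL)^{k-l}\beta<\theta\nu$. If $l<k$, then
  $r$ is a coboundary by (E2). If $l=k$, then $\tau^*$ is a coboundary
  because the cube is contractible, and hence so is $r=Z(\tau^*)$. For
  $l\ge1$ we let $h(\tau^*)$ be a primitive of $r$ as in (E1). For
  $l=0$ we have $r=0$, and we put $h(\tau^*)=0$. This
  proves~\eqref{eq:homotopy}.

  It follows that $Z(\one)=h(\delta\one)=0$, a contradiction.
\end{proof}

\section{Waists and their discretisation}
\label{sec:waists}

\subsection{Scaling behaviour and covers}
\label{sec:scaling}

We define $\Hm^j$ by means of sums of $j$-th powers of diameters,
without a normalising factor. A map which is locally
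$\lambda$-Lipschitz increases $\Hm^j$ by a factor of at most
$\lambda^j$. In particular,
\begin{equation}
  \label{eq:scale}
  \waist_k(M,t^2g)=t^{n-k}\waist_k(M,g).
\end{equation}

Consider a map $M\to\R^k$ which is affine and of rank $k$ on each
$n$-simplex of a smooth triangulation. Its fibres have bounded measure.
Composing it with covering maps, we see that
$\waist_k(M')\le C\vol M'$ for all finite covers $M'$ of $M$, where $C$
depends only on $M$. So~\eqref{eq:main} is sharp up to the constant.

\subsection{From small fibres to small chains}

Let $Y$ be a finite $n$-dimensional simplicial complex with vertex set
$V$. We realise $Y$ in $\R^V$ by barycentric coordinates
$\xi=(\xi_v)_{v\in V}$, and we measure distances in the maximum norm.
Put
\begin{equation*}
  \eta:=\frac1{4(n+1)},
\end{equation*}
so that every point of $Y$ has a coordinate of size at least $4\eta$.
As $Y$ has no $(n+1)$-simplices, we can identify $H_n(Y)$ with the
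group of $n$-cycles.

The distinguished vertex $o$ in the next statement plays a role only in
Section~\ref{sec:any}. No bound on the degrees of $Y$ is assumed.

\begin{prop}
  \label{prop:discr}
  There are constants $C_0,\eps_0>0$, depending only on $n$, with the
  following property. Let $o$ be a vertex of $Y$ and let $P$ be a
  closed oriented triangulated $n$-manifold. Let $\phi\colon P\to Y$
  and $f\colon P\to\R^k$ be continuous, where $1\le k\le n-1$, and let
  $w>0$. Assume that for every $y\in\R^k$ the set
  $F_y:=\phi(f^{-1}(y))$ satisfies
  \begin{align}
    \label{eq:small}
    \Hm^{n-k}(F_y)&<w,\\
    \label{eq:apex}
    \Hm^{n-k}\bigl(F_y\cap\{\xi_o\ge\eta\}\bigr)&<\eps_0.
  \end{align}
  Then there are a $k$-grid $T$ and homomorphisms
  $z\colon C^l(T)\to C_{n-l}(Y)$ such that
  \begin{enumerate}
  \item $\partial z=z\delta$ and $z(\one)=\phi_*[P]$;
  \item for every simplex $\tau$ of $T$ we have $|z(\tau^*)|\le C_0w$,
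    and no simplex in the support of $z(\tau^*)$ contains $o$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Put $j:=n-k$. We will round $\phi$ to a simplicial map by a random
  rule, using independent rules over different vertices of the grid.

  \emph{Step 1: the grid.} Cover each of the compact sets
  $F_y\cap\{\xi_o\ge\eta\}$ and $F_y\cap\{\xi_o\le\eta\}$ by finitely
  many open balls $B(c,\rho)$ with centre in that set and radius
  $0<\rho\le\eta/2$. By~\eqref{eq:small} and~\eqref{eq:apex}, this can
  be done so that the resulting family $\mathcal B(y)$ satisfies
  \begin{equation}
    \label{eq:balls}
    \sum_{\mathcal B(y)}\rho^j\le2w
    \qquad\text{and}\qquad
    \sum_{\mathcal B(y),\ c_o\ge2\eta}\rho^j\le\eps_0.
  \end{equation}
  Since $P$ is compact, $\mathcal B(y)$ also covers $F_{y'}$ for all
  $y'$ in a neighbourhood of $y$. Choose a cube containing $f(P)$, and
  a grid $T$ on it so fine that the closed star of each vertex $u$ lies
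  in one of these neighbourhoods. We obtain finite families
  $\mathcal B_u$ which satisfy~\eqref{eq:balls} and cover $F_y$ for all
  $y$ in the star of $u$.

  \emph{Step 2: critical balls.} For $c\in Y$ let
  $V(c):=\{v\in V\mid c_v\ge2\eta\}$. This set has at most $2n+2$
  elements. For each vertex $u$ of $T$ choose a vector
  $a^u\in[0,\eta]^V$, with all coordinates independent and uniformly
  distributed.

  We call $B(c,\rho)\in\mathcal B_u$ \emph{critical} if there are a
  subset $U\subset N(u)$ and non-empty sets $S_{u'}\subset V(c)$,
  $u'\in U$, such that
  \begin{equation}
    \label{eq:ties}
    \sum_{u'\in U}(\#S_{u'}-1)\ge j
  \end{equation}
  and
  \begin{equation}
    \label{eq:close}
    \bigl|(c_v+a^{u'}_v)-(c_{v'}+a^{u'}_{v'})\bigr|\le4\rho
    \qquad\text{for all $u'\in U$ and $v,v'\in S_{u'}$.}
  \end{equation}
  There are at most $2^{(2n+2)D}$ choices of $U$ and $(S_{u'})$. Fix
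  one which satisfies~\eqref{eq:ties}, and condition on one variable
  $a^{u'}_v$, $v\in S_{u'}$, for each $u'\in U$. Then~\eqref{eq:close}
  confines at least $j$ further independent variables to intervals of
  length $8\rho$. Hence a ball of radius $\rho$ is critical with
  probability at most $C_1\rho^j$, where
  $C_1:=2^{(2n+2)D}(8/\eta)^n$.

  \emph{Step 3: choice of the vectors $a^u$.} Let $\kappa_u$ be the
  number of critical balls in $\mathcal B_u$, and let $\kappa_u'$ be
  the number of those with $o\in V(c)$. By~\eqref{eq:balls}, the random
  variable
  \begin{equation*}
    K_u:=\kappa_u/w+\kappa'_u/\eps_0
  \end{equation*}
  has expectation at most $3C_1$. Each $K_u$ depends on at most $D$ of
  the vectors $a^{u'}$, and each vector affects at most $D$ of the
  variables $K_u$.

  We fix the vectors one after the other. When one vector is fixed,
  Markov's inequality shows that the conditional expectation of a given
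  $K_u$ exceeds $2D$ times its previous value with probability at most
  $1/(2D)$. So we can choose the vector in such a way that this happens
  for no $u$. The conditional expectation of each $K_u$ changes at most
  $D$ times. In the end we therefore have
  \begin{equation*}
    K_u\le C_2:=3C_1(2D)^D\qquad\text{for all $u$.}
  \end{equation*}
  The constant $C_2$ depends only on $n$, and we set
  $\eps_0:=1/(2C_2)$. Then
  \begin{equation}
    \label{eq:kappa}
    \kappa_u\le C_2w\qquad\text{and}\qquad\kappa'_u=0
    \qquad\text{for all $u$.}
  \end{equation}

  \emph{Step 4: the chains.} Subdivide $P$ so finely that $f$ has a
  simplicial approximation $\bar f\colon P\to T$, and that the
  $\phi$-image of each simplex has diameter less than $\eta$ and less
  than all radii occurring in the families $\mathcal B_u$. For a vertex
  $x$ of $P$, let $\bar\phi(x)$ be a vertex $v\in V$ which maximises
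  \begin{equation*}
    \phi(x)_v+a^{\bar f(x)}_v.
  \end{equation*}
  Then $\phi(x)_{\bar\phi(x)}\ge3\eta$, so this coordinate of $\phi$ is
  positive on the whole star of $x$. Thus $\bar\phi$ is a simplicial
  approximation of $\phi$.

  Order the vertices of $T$, and then order those of $P$ so that
  $\bar f$ is non-decreasing. Write $[P]=\sum_s e_s\,[x_0,\dots,x_n]$,
  where $s$ runs through the $n$-simplices, $x_0<\dots<x_n$ are the
  vertices of $s$, and $e_s=\pm1$. For $\alpha\in C^l(T)$ put
  \begin{equation}
    \label{eq:z}
    z(\alpha):=(-1)^{l(l+1)/2}\sum_s e_s\,
    \alpha\bigl([\bar fx_0,\dots,\bar fx_l]\bigr)\,
    [\bar\phi x_l,\dots,\bar\phi x_n],
  \end{equation}
  where simplices with a repeated vertex are zero. Up to the sign, this
  is $\bar\phi_*([P]\frown\bar f^*\alpha)$. The identity
  $\partial([P]\frown\gamma)=(-1)^{l+1}[P]\frown\delta\gamma$ for
  $l$-cochains $\gamma$ gives $\partial z=z\delta$. Moreover,
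  $z(\one)=\bar\phi_*[P]=\phi_*[P]$.

  \emph{Step 5: the supports.} Let $\tau$ have the vertices
  $u_0<\dots<u_l$, and suppose that $s$ contributes a non-zero term to
  $z(\tau^*)$ in~\eqref{eq:z}. Then $\bar fx_r=u_r$ for $r\le l$, and
  the vertices $\bar\phi x_l,\dots,\bar\phi x_n$ are distinct.

  Since $f(x_0)$ lies in the star of $u_0$, the point $\phi(x_0)$ lies
  in some ball $B(c,\rho)\in\mathcal B_{u_0}$. All points $\phi(x_r)$
  are then within $2\rho\le\eta$ of $c$. It follows that
  $\bar\phi x_r\in V(c)$ for all $r$.

  We claim that this ball is critical. The simplex $\bar f(s)$ has at
  most $k+1$ vertices, and they all belong to $N(u_0)$. By
  monotonicity, $U:=\{\bar fx_l,\dots,\bar fx_n\}$ contains none of
  $u_0,\dots,u_{l-1}$, so $\#U\le k+1-l$. For $u'\in U$ put
  \begin{equation*}
    S_{u'}:=\{\bar\phi x_r\mid l\le r\le n,\ \bar fx_r=u'\}.
  \end{equation*}
  Then $\sum_{u'}(\#S_{u'}-1)=(n-l+1)-\#U\ge j$, which
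  is~\eqref{eq:ties}. If $v=\bar\phi x_r$ and $v'$ both belong to
  $S_{u'}$, the choice of $v$ gives
  $\phi(x_r)_v+a^{u'}_v\ge\phi(x_r)_{v'}+a^{u'}_{v'}$. Hence
  $c_v+a^{u'}_v\ge c_{v'}+a^{u'}_{v'}-4\rho$, and~\eqref{eq:close}
  follows by symmetry. This proves the claim.

  So every simplex in the support of $z(\tau^*)$ has all its vertices
  in $V(c)$ for some critical ball $B(c,\rho)\in\mathcal B_{u_0}$.
  By~\eqref{eq:kappa}, there are at most $2^{2n+2}C_2w$ such simplices,
  and none of them contains $o$.
\end{proof}

\section{Complex-like manifolds and their covers}
\label{sec:c-like}

\subsection{Complex-like manifolds}

\begin{defin}
  \label{def:c-like}
  Let $X$ be a finite simplicial complex, and let $M$ be a closed,
  connected and oriented smooth $n$-manifold with a smooth
  triangulation. We say that $M$ is \emph{$X$-like}, with
  \emph{multiplicity} $m\in\Z\setminus\{0\}$ and \emph{bound} $b$, if
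  there are homomorphisms $\Phi\colon C_l(M)\to C^{n-l}(X)$ such that
  \begin{equation*}
    \Phi\partial=\delta\Phi,\qquad
    \Phi[M]=m\one,\qquad
    |\Phi(s)|\le b\quad\text{for every simplex $s$ of $M$.}
  \end{equation*}
\end{defin}

\begin{ex}
  Let $M$ be a graph-like manifold over a graph $X$ as in~\cite{EP}.
  Draw $X$ on $M$ in general position, with each vertex in its vertex
  neighbourhood and each edge running along its edge neighbourhood.
  Intersection numbers with the vertices and edges of $X$ define, with
  suitable signs, a map $\Phi$ of multiplicity $1$. If only finitely
  many triangulated building blocks are used, each with a fixed
  drawing, then the bound does not depend on $X$.
\end{ex}

The definition is of interest only for families with a common bound.
The next theorem provides such families. Their building blocks are the
simplices of one fixed manifold.

\begin{thm}
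  \label{thm:exist}
  Let $X$ be a finite connected simplicial complex of dimension
  $d<n$. There are a closed, connected and oriented smooth $n$-manifold
  $M$ with a smooth triangulation, and integers $m\ne0$ and $b$, with
  the following property. For each connected finite cover $X'\to X$
  there is a connected cover $M'\to M$ of the same degree which, with
  the lifted triangulation, is $X'$-like with multiplicity $m$ and
  bound $b$.
\end{thm}

\subsection{Lifting homology classes}

Let $\pi$ be a countable group. For a non-negatively graded chain
complex $C$ of $\Q\pi$-modules, $H_*(\pi;C)$ denotes the homology of
$\pi$ with coefficients in $C$. We use the following standard
facts~\cite[Ch.~VII]{Br}.
\begin{itemize}
\item The groups $H_*(\pi;C)$ are invariant under equivariant
  quasi-isomorphisms. Short exact sequences of complexes give long
  exact sequences.
\item There is a natural spectral sequence
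  $H_a(\pi;H_l(C))\Rightarrow H_{a+l}(\pi;C)$.
\item If $C$ consists of free modules, then $H_*(\pi;C)$ is the
  homology of the complex of coinvariants $C_\pi$.
\item If $C=S(G)$ is the rational singular chain complex of a
  $\pi$-space $G$, then $H_*(\pi;C)=H_*(E\pi\times_\pi G;\Q)$.
\end{itemize}

Now let $A$ be a chain complex of countable $\Q\pi$-modules with
\begin{equation}
  \label{eq:positive}
  A_l=0\qquad\text{for $l\le0$.}
\end{equation}
By the Dold--Kan correspondence, $A$ is the normalised complex of a
simplicial $\Q\pi$-module. Let $G$ be its geometric realisation. It is
a countable CW complex and an abelian topological group, on which $\Q$
and $\pi$ act by continuous homomorphisms. By~\eqref{eq:positive}, $G$
is connected.

The singular $l$-simplices of $G$ form a $\Q\pi$-module $\hat A_l$
under the pointwise operations. The alternating sum of the face maps
makes $\hat A$ a chain complex. The natural map
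$\iota\colon A\to\hat A$ is an equivariant quasi-isomorphism, and
$H_l(\hat A)=\pi_l(G)$. Evaluating formal linear combinations of
singular simplices pointwise defines a surjective equivariant chain map
\begin{equation*}
  e\colon S(G)\longrightarrow\hat A.
\end{equation*}
In positive degrees, $e_*$ is a left inverse of the Hurewicz map. For
these facts see~\cite[\S\S16, 22, 24]{Ma}.

\begin{lem}
  \label{lem:lift}
  The map $e_*\colon H_n(E\pi\times_\pi G;\Q)\to H_n(\pi;\hat A)$ is
  surjective.
\end{lem}

\begin{proof}
  Let $t$ be the endomorphism of $S(G)$ induced by the map
  $x\mapsto2x$ of $G$. It commutes with $\pi$ and satisfies $et=2e$. In
  particular it preserves $R:=\ker e$.

  By the Milnor--Moore theorem~\cite[Appendix]{MM}, the rational
  Pontryagin algebra of a connected abelian topological group is the
  free graded-commutative algebra on its rational homotopy groups,
  which are embedded by the Hurewicz map. Hence
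  \begin{equation*}
    H_l(G;\Q)=\bigoplus_{r=0}^lH_l^{(r)},
  \end{equation*}
  where $H^{(r)}_l$ is spanned by the products of $r$ generators. The
  map $t$ induces an algebra homomorphism which doubles the generators,
  so it acts on $H^{(r)}_l$ as $2^r$.

  Since $et=2e$, the map $e_*$ vanishes on $H_l^{(r)}$ for $r\ne1$. It
  sends $H_l^{(1)}$ isomorphically onto $H_l(\hat A)$. The long exact
  homology sequence therefore gives
  $H_l(R)=\bigoplus_{r\ne1}H_l^{(r)}$. Consequently,
  \begin{equation*}
    \psi(t):=\prod_{0\le r\le n,\ r\ne1}(t-2^r)
  \end{equation*}
  annihilates $H_l(R)$ for $l\le n$. By the spectral sequence,
  $H_{n-1}(\pi;R)$ has a $t$-invariant filtration with $n$ quotients,
  each of which is annihilated by $\psi(t)$. So $\psi(t)^n=0$ on
  $H_{n-1}(\pi;R)$.

  Let $\alpha\in H_n(\pi;\hat A)$, and let $\beta\in H_{n-1}(\pi;R)$ be
  its image under the connecting homomorphism. Naturality gives
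  $t\beta=2\beta$, and so $\psi(2)^n\beta=0$. As $\psi(2)\ne0$, we get
  $\beta=0$. Thus $\alpha$ lies in the image of $e_*$.
\end{proof}

\subsection{Construction of the manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
  Let $\pi:=\pi_1(X)$, and let $\wt X$ be the universal cover of $X$.
  We consider the finitely supported cochains
  \begin{equation*}
    A_l:=C_c^{n-l}(\wt X;\Q)
  \end{equation*}
  as a chain complex with differential $\delta$. It consists of
  finitely generated free $\Q\pi$-modules.
  Condition~\eqref{eq:positive} holds because $n>d$. Summation over the
  fibres of $\wt X\to X$ identifies $A_\pi$ with
  $C^{n-\bullet}(X;\Q)$. Hence
  \begin{equation*}
    H_n(\pi;\hat A)=H_n(\pi;A)=H^0(X;\Q)=\Q\one.
  \end{equation*}
  By Lemma~\ref{lem:lift}, there is a class
  $\zeta\in H_n(E\pi\times_\pi G;\Q)$ with $e_*\zeta=\one$.

  By Thom's theorem~\cite{Th}, a non-zero multiple of $\zeta$ is the
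  image of the fundamental class of a closed oriented smooth
  $n$-manifold $M$ under a continuous map $M\to E\pi\times_\pi G$. The
  target is connected, and its fundamental group maps onto $\pi$. We
  replace $M$ by the connected sum of its components and of finitely
  many copies of $S^1\times S^{n-1}$. The latter are mapped through
  $S^1$ to loops representing generators of $\pi$. Since $n\ge2$, the
  homology class is unchanged. We may therefore assume that $M$ is
  connected and that $\pi_1(M)\to\pi$ is onto.

  Fix a smooth triangulation of $M$ and an order of its vertices. Let
  $\wt M$ be the connected cover of $M$ with deck group $\pi$. Our map
  lifts to an equivariant map $\wt M\to E\pi\times G$. Projecting to
  $G$, we obtain equivariant chain maps
  \begin{equation*}
    C_\bullet(\wt M;\Q)\longrightarrow S(G)
    \stackrel{e}{\longrightarrow}\hat A.
  \end{equation*}
  The complex on the left is bounded and consists of free
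  $\Q\pi$-modules, and $\iota$ is a quasi-isomorphism. Hence the
  composition is equivariantly chain homotopic to $\iota\wt\Phi$ for
  some equivariant chain map
  $\wt\Phi\colon C_\bullet(\wt M;\Q)\to A$. On coinvariants, $\wt\Phi$
  sends $[M]$ to a non-zero multiple of $\one$. This holds in homology
  by the choice of $\zeta$, and then also for cochains, since
  $A_{n+1}=0$.

  There are only finitely many $\pi$-orbits of simplices in $\wt M$.
  After multiplying $\wt\Phi$ by a positive integer, we may thus assume
  that all cochains $\wt\Phi(s)$ are integral. For the same reason,
  $|\wt\Phi(s)|\le b$ for some $b$. By equivariance, the statement
  about $[M]$ says that there is an integer $m\ne0$ with
  \begin{equation}
    \label{eq:mult}
    \sum_s\wt\Phi(s)(x)=m\qquad\text{for every vertex $x$ of $\wt X$.}
  \end{equation}
  Here $s$ runs through the positively oriented $n$-simplices of
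  $\wt M$, and only finitely many terms are non-zero.

  Finally, write $X'=\pi'\backslash\wt X$ with $\pi'$ of finite index
  in $\pi$, and put $M':=\pi'\backslash\wt M$. Passing to
  $\pi'$-coinvariants, we obtain a chain map
  $\Phi\colon C_\bullet(M')\to C^{n-\bullet}(X')$. Explicitly,
  $\Phi(s)$ is obtained by applying $\wt\Phi$ to a lift of $s$ and
  summing over the fibres of $\wt X\to X'$. So $|\Phi(s)|\le b$,
  and~\eqref{eq:mult} gives $\Phi[M']=m\one$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

Let $X$ and $X_i$ be the complexes of Theorem~\ref{thm:hdx} with
$d=n-1$. Let $M$, $m$ and $b$ be given by Theorem~\ref{thm:exist}, and
let $M_i$ be the $X_i$-like cover of $M$, with chain map $\Phi_i$. We
fix a Riemannian metric on $M$ and lift it to $M_i$. Then $\vol M_i$
and the number of $n$-simplices of $M_i$ are fixed multiples of
$\nu_i$.

\subsection{An estimate from below for sweepouts}

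With a view to Section~\ref{sec:examples}, we prove more than
Theorem~\ref{thm:main} requires. Let
\begin{equation*}
  Y_i:=M_i\cup\bigl(o*M_i^{(n-2)}\bigr)
\end{equation*}
be the complex obtained from $M_i$ by adding the cone over its
$(n-2)$-skeleton, with a new vertex $o$. The $n$-simplices of $Y_i$ are
those of $M_i$, and the simplices not containing $o$ form exactly
$M_i$. We give $Y_i$ the metric used in Proposition~\ref{prop:discr}.

\begin{prop}
  \label{prop:sweep}
  For every $a_0\ge1$ there is $c>0$ such that the following holds for
  all $i$ and all $1\le k\le n-1$. Let $P$ be a closed oriented
  triangulated $n$-manifold, and let $\phi\colon P\to Y_i$ and
  $f\colon P\to\R^k$ be continuous. Assume that $\phi_*[P]=a[M_i]$ with
  $1\le|a|\le a_0$, and that~\eqref{eq:apex} holds for all $y$. Then
  \begin{equation*}
    \sup_y\Hm^{n-k}\bigl(\phi(f^{-1}(y))\bigr)\ge c\,\nu_i.
  \end{equation*}
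\end{prop}

\begin{proof}
  Choose a prime $p>a_0|m|$, and let $L$ and $\theta$ be the
  corresponding constants from Theorem~\ref{thm:hdx}. We may assume
  that the supremum is finite. Let $w$ be any larger number, and let
  $T$ and $z$ be given by Proposition~\ref{prop:discr}.

  No simplex of $z(\tau^*)$ contains $o$, so $z$ takes values in
  $C_\bullet(M_i)$. Hence $\Phi_iz$ is defined, and it reduces modulo
  $p$ to a cochain map
  \begin{equation*}
    Z\colon C^\bullet(T;\F_p)\longrightarrow C^\bullet(X_i;\F_p).
  \end{equation*}
  We have $Z(\one)=am\one\ne0$ and $|Z(\tau^*)|\le bC_0w$ for all
  $\tau$. Since $k\le n-1=d$, Lemma~\ref{lem:fill} gives
  \begin{equation*}
    bC_0w\ge\theta(1+DL)^{-n}\nu_i.
  \end{equation*}
  Letting $w$ decrease to the supremum proves the claim.
\end{proof}

\subsection{Waists of the covers}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Take $P=M_i$, and let $\phi$ be the inclusion of $M_i$ into $Y_i$.
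  Its coordinate $\xi_o$ vanishes, so~\eqref{eq:apex} holds for every
  $f$. The triangulation and the metric of $M_i$ are both lifted from
  $M$. Therefore the barycentric coordinates are $\lambda$-Lipschitz
  functions on $M_i$, with $\lambda\ge1$ independent of $i$, and so
  $\phi$ is $\lambda$-Lipschitz. By Proposition~\ref{prop:sweep}, every
  continuous map $f\colon M_i\to\R^k$ satisfies
  \begin{equation*}
    \sup_y\Hm^{n-k}\bigl(f^{-1}(y)\bigr)\ge\lambda^{-n}c\,\nu_i.
  \end{equation*}
  Since $\nu_i$ is a fixed multiple of $\vol M_i$, this
  is~\eqref{eq:main}.
\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{Families of negatively curved manifolds}

The conclusion of Theorem~\ref{thm:main} passes to every manifold that
dominates $M$.

\begin{prop}
  \label{prop:dom}
  Let $P$ be a closed, connected and oriented Riemannian $n$-manifold
  which admits a map of non-zero degree to $M$. Then $P$ has connected
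  finite covers $P_i$ with $\vol P_i\to\infty$ such that
  $\waist_k(P_i)\ge c\vol P_i$ for some $c>0$, all $i$ and all
  $1\le k\le n-1$.
\end{prop}

\begin{proof}
  We may assume that the map is smooth, and that it has degree
  $a_0>0$. Let $P_i$ be a component of the pull-back of $M_i\to M$ to
  $P$. Denote by $d_i$, $d_i'$ and $a_i$ the degrees of $M_i\to M$,
  $P_i\to P$ and $P_i\to M_i$. Then $a_id_i=a_0d_i'$ and $d_i'\le d_i$.
  Hence $1\le a_i\le a_0$ and $d_i/a_0\le d_i'\le d_i$. In particular,
  $\vol P_i$ is comparable with $\nu_i$.

  The maps $P_i\to M_i\subset Y_i$ have a common Lipschitz constant,
  and their coordinate $\xi_o$ vanishes. So we can apply
  Proposition~\ref{prop:sweep} as in the proof of
  Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
  We combine Proposition~\ref{prop:dom} with three known results, in
  which all manifolds are closed, connected and oriented.
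  \begin{enumerate}
  \item By Sun~\cite{Su}, every hyperbolic $3$-manifold has a finite
    cover which maps with degree $2$ to any given $3$-manifold. (For a
    non-orientable hyperbolic manifold, we first pass to the
    orientation cover.)
  \item By Gaifullin~\cite{Ga}, every smooth $4$-manifold is the target
    of a map of non-zero degree from a hyperbolic $4$-manifold.
  \item By Ontaneda~\cite{On}, for every $\eps>0$, every smooth
    $n$-manifold is the target of a map of non-zero degree from an
    $n$-manifold with sectional curvature in $[-1-\eps,-1]$.\qedhere
  \end{enumerate}
\end{proof}

\subsection{Constant volume and arbitrarily large waists}
\label{sec:any}

Let $n\ge3$, and let $Q$ be a closed connected smooth $n$-manifold. We
implant $M_i$ in a cube $I$ contained in a chart of $Q$. The cone in
$Y_i$ removes the topological obstruction to doing so. As the cone has
dimension $n-1$, it can be made very large at no cost in volume.

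Fix $i$, and let $\mu_i$ be the number of $n$-simplices of $M_i$.
Choose disjoint affine $n$-simplices $\Delta_s$ in the interior of $I$,
one for each $n$-simplex $s$ of $M_i$. Let $W$ be the closure of their
complement in $I$.

\begin{lem}
  \label{lem:map}
  There is a piecewise linear map $\phi\colon I\to Y_i$ which sends
  $\partial I$ to $o$, sends $W$ into the $(n-1)$-skeleton of $Y_i$,
  and maps each $\Delta_s$ onto $s$ by an orientation-preserving affine
  bijection.
\end{lem}

\begin{proof}
  Choose the affine bijections. Then $\phi$ is prescribed on
  $\partial W$, with values in the $(n-1)$-skeleton $Y'$ of $Y_i$.
  Collapsing the cone shows that $Y'$ is homotopy equivalent to a wedge
  of $(n-1)$-spheres. As $n\ge3$, it is simply connected and
  $(n-2)$-connected, and $\pi_{n-1}(Y')=H_{n-1}(Y')$.

  The only obstruction to extending $\phi$ to a map $W\to Y'$ therefore
  lies in
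  \begin{equation*}
    H^n\bigl(W,\partial W;\pi_{n-1}(Y')\bigr)=H_{n-1}(Y').
  \end{equation*}
  It is the class $\phi_*[\partial W]$, which is represented by
  $-\sum_s\partial s=-\partial[M_i]=0$. So an extension exists. By
  relative simplicial approximation~\cite{Ze}, it can be chosen
  piecewise linear.
\end{proof}

We extend $\phi$ to $Q$ by the constant value $o$.

\begin{lem}
  \label{lem:metric}
  For every $R\ge1$ there is a smooth metric $g$ on $Q$ with
  $\vol(Q,g)\le\mu_i+1$ for which $\phi$ is $1$-Lipschitz on $Q$ and
  locally $R^{-1}$-Lipschitz on $\phi^{-1}\{\xi_o>0\}$.
\end{lem}

\begin{proof}
  Triangulate $I$ so that $\phi$ is affine on each simplex and the
  $\Delta_s$ are subcomplexes. Let $\Sigma$ be the $(n-1)$-skeleton of
  this triangulation. On $Q\setminus\Sigma$, let $q_0$ be the pull-back
  under $\phi$ of the Euclidean metric in barycentric coordinates. Put
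  $q:=q_0$ on the simplices $\Delta_s$ and $q:=R^2q_0$ elsewhere.

  The tensor $q$ is smooth, bounded and positive semidefinite on
  $Q\setminus\Sigma$. Outside the $\Delta_s$ it is degenerate, because
  $\phi$ has rank at most $n-1$ there. Each $\Delta_s$ has $q$-volume
  $\sqrt{n+1}/n!\le1$. So the total $q$-volume is at most $\mu_i$, for
  every $R$.

  Choose a smooth metric $g_0\ge q$ on $Q$. Let
  $\chi_\eps\colon Q\to[0,1]$ be smooth, equal to $1$ near $\Sigma$,
  and supported in the $\eps$-neighbourhood of $\Sigma$. For
  $0<\eps\le1$,
  \begin{equation*}
    g:=(1-\chi_\eps)\,q+(\chi_\eps+\eps)\,g_0
  \end{equation*}
  is a smooth metric with $q\le g\le2g_0$. It tends to $q$ pointwise on
  $Q\setminus\Sigma$ as $\eps\to0$. By dominated convergence,
  $\vol(Q,g)\le\mu_i+1$ for small $\eps$.

  The map $\phi$ is Lipschitz, and its differential has norm at most
  $1$ almost everywhere with respect to $g$. The open set
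  $\phi^{-1}\{\xi_o>0\}$ is disjoint from all $\Delta_s$, so there the
  norm is at most $R^{-1}$. As the maximum norm is bounded by the
  Euclidean norm, both Lipschitz bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:any}]
  Let $c$ be the constant of Proposition~\ref{prop:sweep} for $a_0=1$.
  Let $g_i$ be the metric of Lemma~\ref{lem:metric} with
  $R:=1+c\nu_i/\eps_0$. We claim that
  \begin{equation}
    \label{eq:claim}
    \waist_k(Q,g_i)\ge c\,\nu_i\qquad\text{for all $1\le k\le n-1$.}
  \end{equation}

  Suppose that $f\colon Q\to\R^k$ is continuous and that
  $w:=\sup_y\Hm^{n-k}(f^{-1}(y))<c\nu_i$. Let $P$ be the sphere obtained
  by gluing two copies of $I$ along their boundaries, oriented like the
  first copy. Define $\hat f\colon P\to\R^k$ to be $f$ on both copies.
  Define $\hat\phi\colon P\to Y_i$ to be $\phi$ on the first copy and
  $o$ on the second. Every open $n$-simplex of $Y_i$ is covered exactly
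  once, with positive orientation, so $\hat\phi_*[P]=[M_i]$.

  The set $F_y:=\hat\phi(\hat f^{-1}(y))$ is contained in
  $\phi(f^{-1}(y))\cup\{o\}$. Since $n-k\ge1$, Lemma~\ref{lem:metric}
  gives
  \begin{equation*}
    \Hm^{n-k}(F_y)\le w
    \qquad\text{and}\qquad
    \Hm^{n-k}\bigl(F_y\cap\{\xi_o\ge\eta\}\bigr)\le w/R<\eps_0
  \end{equation*}
  for all $y$. This contradicts Proposition~\ref{prop:sweep},
  and~\eqref{eq:claim} follows.

  The metric $\wt g_i:=\vol(Q,g_i)^{-2/n}g_i$ has volume one. Since
  $\mu_i$ is a fixed multiple of $\nu_i$, \eqref{eq:scale}
  and~\eqref{eq:claim} yield
  \begin{equation*}
    \waist_k(Q,\wt g_i)\ge\frac{c\,\nu_i}{(\mu_i+1)^{(n-k)/n}}
    \ge c'\nu_i^{k/n}
  \end{equation*}
  with $c'>0$ independent of $i$. The right hand side tends to infinity
  for every $1\le k\le n-1$.
\end{proof}

\begin{rmk}
  Our construction gives no control on the curvature of the metrics
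  $g_i$. It leaves open whether an $(n-1)$-expander family can consist
  of spheres when $n\ge3$. We also do not know whether the covers in
  Corollary~\ref{cor:hyp} can be chosen with injectivity radius tending
  to infinity.
\end{rmk}

\end{document}
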